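\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SN}{\mathbb S_N}
\newcommand{\Sx}{\mathbb S_x}
\newcommand{\Band}{\mathrm{Band}}
\newcommand{\Crt}{\mathscr C}
\newcommand{\M}{\mathbf M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Gibbs measure below the dynamical temperature]{The geometry of the Gibbs measure of pure spherical spin glasses below the dynamical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Gibbs measure of the pure $p$-spin spherical model, $p\ge3$, at every temperature below the dynamical one. For all $\beta$ above the static critical point $\beta_c$, the measure lives on thin bands around the few highest critical points of the Hamiltonian. This was known only for large $\beta$. In the same range we show that the normalized partition function has a stable limit law, that the masses of the bands are asymptotically Poisson--Dirichlet, and that there is no temperature chaos. For $\beta_d<\beta\le\beta_c$, a typical configuration lies in the band of exactly one local maximum at an explicit energy, and the measure is shattered on all of $(\beta_d,\beta_c)$. At $\beta_c$ the partition function is asymptotic to half its mean, and we determine the critical window.
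\end{abstract}

\maketitle

\section{Introduction}

Fix $p\ge3$, let $\SN=\{\sigma\in\mathbb R^N:\|\sigma\|^2=N\}$, and write $R(x,y)=\langle x,y\rangle/N$ for $x,y\in\mathbb R^N$. With i.i.d.\ standard Gaussian coefficients $J_{i_1,\dots,i_p}$, the pure $p$-spin Hamiltonian is
\[
H_N(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
\]
Its covariance on $\SN$ is $NR(\sigma,\sigma')^p$. If $\mu_N$ is the uniform probability measure on $\SN$, put
\[
Z_{N,\beta}(B)=\int_Be^{\beta H_N}d\mu_N,\qquad Z_{N,\beta}=Z_{N,\beta}(\SN),\qquad G_{N,\beta}(B)=Z_{N,\beta}(B)/Z_{N,\beta}.
\]

Subag \cite{Geo} proved that, for sufficiently large $\beta$, the Gibbs measure $G_{N,\beta}$ splits into bands around the extreme critical points of $H_N$. (He uses $e^{-\beta H_N}$ and minima, which is equivalent.) We prove his theorem in the whole low temperature phase, and we find the limiting masses of the bands. We then follow the decomposition through the static transition, up to the dynamical temperature.

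The statements involve a few explicit quantities. Let $s=\sqrt{p(p-1)}$ and $E_\infty=2s/p$. For $E>E_\infty$ let $g(E)$ be the smaller root of $pE=g^{-1}+s^2g$, and let $z(E)=s^2g(E)^2\in(0,1)$. The complexity and the TAP free energy are
\begin{align*}
\Theta(E)&=\tfrac12-\tfrac12\log p-\tfrac12E^2+\tfrac12z(E)-\log g(E),\\
\Lambda(E,q)&=\tfrac12\log(1-q^2)+\beta Eq^p+\tfrac12\beta^2\big(1-q^{2p}-pq^{2p-2}(1-q^2)\big).
\end{align*}
The function $\Theta$ decreases and has a unique zero $E_0>E_\infty$. We set $c_p=-\Theta'(E_0)$. The dynamical inverse temperature is given by $\beta_d^2=(p-1)^{p-1}/(p(p-2)^{p-2})$. For $\beta>\beta_d$ let $\bar q=\bar q(\beta)$ be the largest root in $(0,1)$ of the first equation below, and define $\bar E(\beta)$ by the second:
\begin{equation}\label{eq:bar}
p\beta^2\bar q^{\,2p-4}(1-\bar q^2)=1,\qquad \bar E(\beta)=\frac{1+(p-1)(1-\bar q^2)}{\sqrt{p(1-\bar q^2)}}.
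\end{equation}
The function $\bar E$ increases from $E_\infty$ to $\infty$, and the static critical point $\beta_c>\beta_d$ is the solution of $\bar E(\beta_c)=E_0$. Finally, for $\beta>\beta_d$, let $E_*=\min\{\bar E(\beta),E_0\}$ and let $q_*=q_*(\beta)$ be the largest root in $(0,1)$ of
\begin{equation}\label{eq:qstar}
w(q):=\beta q^{p-2}(1-q^2)=g(E_*).
\end{equation}
For $\beta>\beta_c$ this is the overlap $q_*$ of \cite{Geo}. We write
\[
\Band(x,\eps)=\{\sigma\in\SN:|R(\sigma,x)-q_*|\le\eps\}.
\]

Let $x_1,x_2,\dots$ be the critical points of $H_N$ on $\SN$, in decreasing order of their values. For odd $p$ set $\iota=1$ and $[k]=\{1,\dots,k\}$. For even $p$ we list one point from each antipodal pair, and set $x_{-i}=-x_i$, $\iota=2$ and $[k]=\{\pm1,\dots,\pm k\}$. Let $G^{K,i}$ be $G_{N,\beta}$ conditioned on $\Band(x_i,KN^{-1/2})$.

\begin{thm}[Geometry in the low temperature phase]\label{thm:low}
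For every $\beta>\beta_c$ the following hold.
\begin{enumerate}
\item Asymptotic support:
\[
\lim_{k,K\to\infty}\liminf_{N\to\infty}\E\,G_{N,\beta}\Big(\bigcup_{i\in[k]}\Band(x_i,KN^{-1/2})\Big)=1.
\]
\item States are pure: for any $i$ and $K>0$,
\[
\lim_{K'\to\infty}\limsup_{N\to\infty}\E\,G^{K,i}\otimes G^{K,i}\big\{|R(\sigma,\sigma')-q_*^2|>K'N^{-1/2}\big\}=0.
\]
For even $p$ the same holds for $G^{K,i}\otimes G^{K,-i}$, with $-q_*^2$ in place of $q_*^2$.
\item Orthogonality of states: for $i\ne\pm j$ and $K,\eps>0$,
\[
\lim_{N\to\infty}\E\,G^{K,i}\otimes G^{K,j}\{|R(\sigma,\sigma')|>\eps\}=0.
\]
\end{enumerate}
\end{thm}

For $\beta\le\beta_c$ boundedly many bands no longer suffice, but a decomposition persists. Let $\Crt_\delta$ be the set of critical points $x$ with $|H_N(x)/N-E_*|\le\delta$. In the next theorem $\sigma,\sigma'$ are independent samples from $G_{N,\beta}$, and probabilities refer to the joint law of the disorder and the samples.

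\begin{thm}[Geometry between the two transitions]\label{thm:mid}
Let $\beta_d<\beta\le\beta_c$ and let $\delta>0$ be small enough.
\begin{enumerate}
\item Asymptotic support: with probability tending to $1$ there is exactly one $x=x(\sigma)\in\Crt_\delta$ with $\sigma\in\Band(x,\delta)$, and it is a local maximum. The following sequences are tight:
\[
\frac{H_N(x)-NE_*}{\sqrt N},\qquad \sqrt N\,(R(\sigma,x)-q_*),\qquad \log G_{N,\beta}(\Band(x,\delta))+N\Theta\Big(\frac{H_N(x)}N\Big).
\]
\item States are pure: if $\sigma_1,\sigma_2$ are sampled independently from $G_{N,\beta}$ conditioned on $\Band(x(\sigma),\delta)$, then $\sqrt N(R(\sigma_1,\sigma_2)-q_*^2)$ is tight.
\item Orthogonality of states: $R(x(\sigma),x(\sigma'))$ and $R(\sigma,\sigma')$ tend to $0$ in probability.
\end{enumerate}
\end{thm}

By part (3), the range of $\beta$ in Theorem \ref{thm:low} cannot be enlarged to include $\beta_c$.

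\begin{cor}[Shattering]\label{cor:shatter}
Let $\beta_d<\beta<\beta_c$ and let $\delta>0$ be small enough. There is $c>0$ such that, with probability tending to $1$, there are sets $\mathcal S_j\subset\SN$ at pairwise distances at least $\delta\sqrt N/2$, each contained in $\Band(x,\delta)$ for some $x\in\Crt_\delta$, with
\[
\max_jG_{N,\beta}(\mathcal S_j)\le e^{-cN},\qquad \sum_jG_{N,\beta}(\mathcal S_j)\ge1-e^{-cN}.
\]
\end{cor}

\subsection*{The free energy}
With $z_0=z(E_0)$, put
\begin{equation}\label{eq:mN}
m_N=NE_0-\frac{\log N}{2c_p}+\frac1{c_p}\log\Big(\frac{g(E_0)}{\iota}\sqrt{\frac p{\pi(1-z_0)}}\Big).
\end{equation}
For $\beta>\beta_c$ define $m=c_p/(\beta q_*^p)$, which lies in $(0,1)$, and
\[
V_N=\big[(1-q_*^2)(2-p(1-q_*^2))\big]^{-1/2}\exp\big\{N\Lambda(E_0,q_*)+\beta q_*^p(m_N-NE_0)\big\}.
\]

\begin{thm}\label{thm:FE}\leavevmode
\begin{enumerate}
\item For $\beta>\beta_c$, $Z_{N,\beta}/V_N$ converges in law to the positive $m$-stable variable $S$ with
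\[
\E e^{-tS}=\exp\big\{-c_p^{-1}\Gamma(1-m)(1-z_0)^{m(3-m)/4}(\iota t)^m\big\},\qquad t\ge0.
\]
\item Let $t\in\mathbb R$, $\beta_N=\beta_c+tN^{-1/2}$ and $q_c=q_*(\beta_c)$. Then, in probability,
\[
\frac{Z_{N,\beta_N}}{\E Z_{N,\beta_N}}\longrightarrow\PP\Big\{\cN\big(0,1-\tfrac p2(1-q_c^2)\big)>tq_c^p\Big\}.
\]
In particular the limit at $\beta_c$ is $1/2$.
\end{enumerate}
\end{thm}

\subsection*{Absence of temperature chaos}
Let $\eta_1>\eta_2>\cdots$ be the points of a Poisson process of intensity $e^{-c_py}dy$. Independently, let $\Delta_i$ be i.i.d.\ with $\log\Delta_i\sim\cN(-\frac32\log(1-z_0),-2\log(1-z_0))$. For $\beta>\beta_c$ define
\[
\mathsf w_i(\beta)=\frac{e^{\beta q_*(\beta)^p\eta_i}\Delta_i^{-1/2}}{\sum_je^{\beta q_*(\beta)^p\eta_j}\Delta_j^{-1/2}}.
\]

\begin{thm}\label{thm:chaos}
Let $\eps_N\to0$ with $\eps_N\sqrt N\to\infty$. The variables $\iota\,G_{N,\beta}(\Band(x_i,\eps_N))$, indexed by $i\ge1$ and $\beta>\beta_c$, converge to $\mathsf w_i(\beta)$ in finite-dimensional distributions. The decreasing rearrangement of $(\mathsf w_i(\beta))_i$ has the Poisson--Dirichlet law $PD(m,0)$.

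For $\beta_1,\beta_2>\beta_c$, the law of $R(\sigma,\sigma')$ under $G_{N,\beta_1}\otimes G_{N,\beta_2}$ converges in distribution to
\[
(1-\Upsilon)\delta_0+\Upsilon\,\delta_{q_{12}},\qquad q_{12}=q_*(\beta_1)q_*(\beta_2),\qquad\Upsilon=\sum_i\mathsf w_i(\beta_1)\mathsf w_i(\beta_2)\in(0,1),
\]
where for even $p$ one replaces $\delta_{q_{12}}$ by $(\delta_{q_{12}}+\delta_{-q_{12}})/2$. Thus there is no temperature chaos anywhere in the low temperature phase.
\end{thm}

\subsection*{Structure of the paper}
Section \ref{sec:earlier} discusses earlier work and states the results we quote. Section \ref{sec:outline} outlines the proofs. Sections \ref{sec:dec} and \ref{sec:values} contain preliminaries. Section \ref{sec:mass} computes the mass of one band, and Section \ref{sec:restr} shows that the complement of the bands is negligible. The theorems are proved in Sections \ref{sec:low} and \ref{sec:mid}. The appendix treats determinants and the Kac--Rice formula for several points.

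\section{Earlier and related works}\label{sec:earlier}

\subsection{The Gibbs measure and the free energy}
The picture we prove comes from the physics literature \cite{CHS,KPV,CS}. For large $\beta$, Theorem \ref{thm:low}, the tightness of $\log(Z_{N,\beta}/V_N)$ and the absence of temperature chaos are due to Subag \cite{Geo}. This is also the range stated in his recent survey \cite{Survey}. The Poisson limit for the logarithms of the masses was predicted in \cite[Section 12]{Geo}. Ben Arous, Subag and Zeitouni \cite{BSZ} treated mixed models close to pure ones, again for large $\beta$.

At all temperatures, the leading order of the free energy is known from the Parisi formula \cite{Tal,Chen} and from the TAP approach \cite{TAP}. For even $p$, Panchenko and Talagrand \cite{PT} showed that the overlap at two low temperatures concentrates on $\{0,\pm q_{12}\}$. The ratio $Z_{N,\beta}/\E Z_{N,\beta}$ is the likelihood ratio of the spiked tensor model, whose detection threshold is $\beta_c$ by Jagannath, Lopatto and Miolane \cite{JLM}. The analogue of Theorem \ref{thm:FE} for the random energy model is in \cite{BKL}.

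Ben Arous and Jagannath \cite{BJ} proved shattering at the level of free energies, on a subinterval of $(\beta_d,\beta_c)$ for $p\ge4$ and on the whole interval for $p=3$. El Alaoui, Montanari and Sellke \cite{EMS} proved shattering of the Gibbs measure for large $p$, on a subinterval; see also \cite{AES}. Kim \cite{Kim} gave obstructions to shattering for $\beta\le\beta_d$.

\subsection{Critical points and values}
Let $\Crt(I)$ be the set of critical points with $H_N(x)\in I$. The mean of its size was computed by Auffinger, Ben Arous and \v Cern\'y \cite{ABC}. We use two finer results. The first combines Theorem 5 and Lemmas 6 and 7 of \cite{Second}.

\begin{thm}[Subag]\label{thm:pairs}
For $E\in(E_\infty,E_0]$ and $\eps>0$ there are $\delta,c>0$ such that, for large $N$, the mean number of pairs $x,x'\in\Crt((N(E-\delta),N(E+\delta)))$ with $\eps<|R(x,x')|<1$ is at most $e^{N(2\Theta(E)-c)}$.
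\end{thm}

\begin{thm}[Subag and Zeitouni {\cite[Theorem 1, Corollary 2]{SZ}}]\label{thm:SZ}
The point process $\sum_{i\ge1}\delta_{H_N(x_i)-m_N}$ converges in law to $\sum_i\delta_{\eta_i}$, and $\max H_N-m_N$ converges in law to $\eta_1$.
\end{thm}

The constant term of $m_N$ is the one that makes the intensity converge to $e^{-c_py}$ \cite[Proposition 3]{SZ}. Its expression in \eqref{eq:mN} follows from \eqref{eq:rho} below.

\subsection{Random matrices}
Let $\mathbf W_n$ be a GOE matrix normalized so that its limiting spectral law $\varrho$ is the semicircle law on $[-2,2]$. The following is the central limit theorem for linear statistics \cite{Joh,BY}. The form with $t_n\to t$ follows from the functional limit theorem for the resolvent in \cite{BY}.

\begin{thm}\label{thm:CLT}
If $t_n\to t=z^{1/2}+z^{-1/2}$ with $z\in(0,1)$, and $v=-\frac12\log(1-z)$, then $\log|\det(t_n-\mathbf W_n)|-n\int\log(t_n-\lambda)\varrho(d\lambda)$ converges in law to $\cN(-v,4v)$.
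\end{thm}

We also use Gaussian concentration, the convergence $\lambda_{\max}(\mathbf W_n)\to2$, and the bound $\PP\{\lambda_{\max}(\mathbf W_n)\le2-\eps\}\le e^{-c(\eps)n^2}$; see \cite{AGZ}.

\section{Outline of the proofs}\label{sec:outline}

\subsection*{Restriction to bands}
The main difficulty is to attach a critical point to a typical configuration. In \cite{Geo} this is done by covering a level set with small caps, which requires large $\beta$. Instead we start from $\sigma$ and maximize $H_N$ over the section $\{x:R(x,\sigma)=q_*\}$. The maximizer is described by its energy $E$ and by the normal component $\lambda$ of the gradient. Under the law tilted by $e^{\beta H_N(\sigma)}$, the Kac--Rice exponent for such points is a concave function of $(E,\lambda)$. On the half-plane $E\le E_0$ it is maximal at $(E_*,0)$. So the maximizer is almost a critical point of $H_N$, and a true local maximum lies nearby.

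This step is inspired by topological trivialization \cite{Fyo,BCNS} and by Kac--Rice computations in planted models \cite{BMMN,HMP}.

\subsection*{The mass of a band}
It was found in \cite{Geo}, using \cite{BL}, that for large $\beta$ the fluctuations of the mass of a band come from the Hessian at its center. We show by an $L^2$ computation that, for all $\beta>\beta_d$, the random factor is a multiple of $|\det\nabla^2H_N(x)|^{-1/2}$. The plain second moment fails near $\beta_d$. We truncate it with Guerra's replica symmetric bound \cite{Gue} at constrained overlap, as in \cite{EK}. Tilting changes the Hessian by a rank one matrix, a fact also used in \cite{Kim}.

\subsection*{Summation over bands}
Determinants at almost orthogonal critical points are asymptotically independent. We prove this for any number of points, extending the two-point analysis of \cite{Second}. It gives a marked Poisson limit for $\beta>\beta_c$ and a law of large numbers for $\beta\le\beta_c$.

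\medskip
Below, $C$ and $c$ are positive constants independent of $N$, and w.h.p.\ means with probability tending to $1$. A statement proved along arbitrary sequences of parameters will be used in its equivalent uniform form. We often write $Z$ and $G$ for $Z_{N,\beta}$ and $G_{N,\beta}$.

\section{Decomposition around critical points}\label{sec:dec}

Let $\omega(a)=\int\log|a-s\lambda|\varrho(d\lambda)$. This function is continuous on $\mathbb R$ and concave on $[2s,\infty)$. For $E>E_\infty$,
\[
\omega(pE)=\tfrac12z(E)-\log g(E),\qquad\omega'(pE)=g(E).
\]
Denote by $\mathrm{GOE}_k$ the law of a symmetric matrix of size $N-k$ whose entries on and above the diagonal are independent centered Gaussians of variance $(1+\delta_{ij})s^2/N$.

Fix $x\in\SN$. Let $\nabla H_N$ and $\nabla^2H_N$ be the spherical gradient and Hessian, and let $\M=\M(x)$ be the restriction to $x^\perp$ of the Euclidean Hessian of the polynomial $H_N$. By homogeneity, $\nabla^2H_N(x)=\M-pH_N(x)/N$. Take $x$ as a coordinate axis and group the monomials by their degree in the other coordinates, as in \cite[Section 4]{Geo}. This shows that
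\begin{equation}\label{eq:laws}
H_N(x)\sim\cN(0,N),\qquad\nabla H_N(x)\sim\cN(0,p\mathbf I),\qquad\M\sim\mathrm{GOE}_1
\end{equation}
are independent, and it also gives the following description of the law $\PP_{u,0}$ of $H_N$ given $H_N(x)=u$ and $\nabla H_N(x)=0$. Let $\Sx=\SN\cap x^\perp$, with uniform probability measure $\mu_x$. Then
\[
\beta H_N\big(qx+\sqrt{1-q^2}\,\tau\big)=\beta uq^p+X_q(\tau),\qquad\tau\in\Sx,
\]
where $X_q$ is centered Gaussian with covariance $N\nu_q(R(\tau,\tau'))$,
\[
\nu_q(t)=\beta^2\big[(q^2+(1-q^2)t)^p-q^{2p}-pq^{2p-2}(1-q^2)t\big].
\]
Moreover the field $X_q(\tau)-\frac12w(q)\langle\tau,\M\tau\rangle$ is independent of $\M$.

Put $\mathfrak n_q(d\tau)=e^{X_q(\tau)-N\nu_q(1)/2}\mu_x(d\tau)$ and $L_q=\mathfrak n_q(\Sx)$, so that $\E_{u,0}L_q=1$. Under $\PP_{u,0}$,
\begin{equation}\label{eq:slice}
Z\{\sigma:R(\sigma,x)\in I\}=\int_Ik_N(q)e^{N\Lambda(u/N,q)}L_q\,dq,\qquad k_N(q)\sim\sqrt{\frac N{2\pi}}(1-q^2)^{-3/2},
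\end{equation}
with $k_N$ deterministic. Let $\PP^{q,\tau}$ have density $e^{X_q(\tau)-N\nu_q(1)/2}$ with respect to $\PP_{u,0}$. It is a Gaussian shift, under which
\begin{equation}\label{eq:shift}
X_q\text{ is shifted by }N\nu_q(R(\cdot,\tau)),\qquad\M\text{ is shifted by }s^2w(q)\tau\tau^T/N.
\end{equation}
If $f(H_N)$ is invariant under rotations fixing $x$, then $\E_{u,0}[L_qf]=\E^{q,\tau}f$.

When $E=H_N(x)/N>E_\infty$, define the normalized determinant
\[
\Delta=\Delta(x)=g(E)^{-1}e^{-N\omega(pE)}|\det\nabla^2H_N(x)|.
\]
Suppose $u/N\to E>E_\infty$ and let $v=-\frac12\log(1-z(E))$. By Lemma \ref{lem:det}, under $\PP_{u,0}$ the variable $\log\Delta$ converges to $\cN(-v,4v)$, and the positive moments of $\Delta$ converge. In particular $\E_{u,0}\Delta\to e^v$. Let $\hat\PP_u$ have density $\Delta/\E_{u,0}\Delta$ with respect to $\PP_{u,0}$. Events of vanishing probability under $\PP_{u,0}$ have vanishing probability under $\hat\PP_u$. Under $\hat\PP_u$, the law of $\Delta$ converges to the law $\mathcal L_E$ of $e^{\cN(3v,4v)}$.

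The Kac--Rice formula with weights \cite[Theorem 6.4]{AW} states that, for $f\ge0$ invariant under simultaneous rotations of its arguments and $I\subset(NE_\infty,\infty)$,
\begin{equation}\label{eq:KR}
\E\sum_{x\in\Crt(I)}f(x,H_N)=\int_I\rho_N(u)\,\hat\E_uf\,du.
\end{equation}
Here $\rho_N(u)=\mathrm{Vol}(\SN)(2\pi p)^{-(N-1)/2}(2\pi N)^{-1/2}e^{-u^2/2N}\E_{u,0}|\det\nabla^2H_N(x)|$. Since $\mathrm{Vol}(\SN)\sim\pi^{-1/2}(2\pi e)^{N/2}$, locally uniformly in $E>E_\infty$ we have
\begin{equation}\label{eq:rho}
\rho_N(NE)\sim g(E)\sqrt{\frac p{\pi N(1-z(E))}}\;e^{N\Theta(E)}.
\end{equation}
In particular $\rho_N(m_N+y)\to\iota e^{-c_py}$.

\section{Important overlap values}\label{sec:values}

Let $\Phi(E,q)=\Theta(E)+\Lambda(E,q)$. From now on $\beta>\beta_d$ is fixed and, outside the appendix and unless stated otherwise,
\[
g=g(E_*),\quad z=z(E_*),\quad v=-\tfrac12\log(1-z),\quad b=1-q_*^2,\quad F=\Phi(E_*,q_*),\quad\gamma=\partial_E\Phi(E_*,q_*).
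\]

\begin{lem}\label{lem:calc}\leavevmode
\begin{enumerate}
\item $q_*^2>(p-2)/(p-1)\ge1/2$. At $(E_*,q_*)$ we have $\partial_q\Phi=0$ and $\partial_q^2\Phi=-(1-z)(2-pb)/b^2<0$.
\item For every $\beta>\beta_d$, $\Phi$ has value $\beta^2/2$ and gradient zero at $(\bar E,\bar q)$. Also $\bar E'(\beta)=\bar q^{\,p}$.
\item If $\beta\le\beta_c$ then $(E_*,q_*)=(\bar E,\bar q)$, so $F=\beta^2/2$ and $\gamma=0$. Moreover $pg^2=b$, and the Hessian of $\Phi$ at this point is negative definite with determinant $2(1-z)/b^2$.
\item If $\beta>\beta_c$ then $F=\Lambda(E_0,q_*)$ and $\gamma=\beta q_*^p-c_p>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiation gives
\begin{equation}\label{eq:der}
\partial_q\Phi=\beta q^{p-1}\big(pE-w(q)^{-1}-s^2w(q)\big),\qquad\partial_E\Phi=\beta q^p-E+pg(E),
\end{equation}
and $g'(E)=-pg(E)^2/(1-z(E))$.

We begin with $(E,q)=(\bar E,\bar q)$, and in this paragraph $b,g,z$ are evaluated there. The function $Q^{p-2}(1-Q)$ is maximal at $Q=(p-2)/(p-1)$. Hence $(p-1)b<1$, and $\bar q$ increases with $\beta$. By \eqref{eq:bar},
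\[
g=\sqrt{b/p}=w(q),\qquad z=(p-1)b,\qquad\beta q^p=g/b-g=E-pg.
\]
So both derivatives in \eqref{eq:der} vanish. Substituting,
\[
\Phi-\tfrac12\beta^2=\tfrac12\big(1+z-(E-\beta q^p)^2-q^2\big)=\tfrac12(b+z-pb)=0.
\]
From \eqref{eq:bar}, $d\bar E/db=-(1-z)/(2b\sqrt{pb})$ and $d\log\beta/db=-(1-z)/(2q^2b)$, whence $\bar E'(\beta)=q^p$. This proves (2).

The function $w$ decreases for $q^2\ge(p-2)/p$. Therefore $q_*=\bar q$ for $\beta\le\beta_c$, while $q_*>\bar q(\beta_c)$ for $\beta>\beta_c$. In the latter case $\beta q_*^p>\beta_c\bar q(\beta_c)^p=c_p$, which proves (4). In both cases $\partial_q\Phi=0$ by \eqref{eq:qstar}, and $\partial_q^2\Phi=\beta q_*^{p-1}w'(q_*)(1-z)/g^2$, which simplifies to the expression in (1). For $\beta\le\beta_c$ the other second derivatives are $\partial_E^2\Phi=-(1+b)/(1-z)$ and $(\partial_E\partial_q\Phi)^2=p(1-b)/b$. This gives the determinant in (3).
\end{proof}

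We take $\delta>0$ so small that, on the box $|E-E_*|\le\delta$, $|q-q_*|\le\delta$, we have $E>E_\infty$, $q\in(0,1)$ and $\partial_q^2\Phi<0$. We also require that on this box the Hessian of $\Phi$ is negative definite if $\beta\le\beta_c$, and that $\gamma/2\le\partial_E\Phi\le2\gamma$ if $\beta>\beta_c$.

By \eqref{eq:shift} and Lemma \ref{lem:det}, $\E^{q,\tau}\Delta^2\le C$ when $(u/N,q)$ is in the box. Hence
\begin{equation}\label{eq:bdd}
\hat\E_uL_q\le C.
\end{equation}
Together with \eqref{eq:slice}, \eqref{eq:KR} and \eqref{eq:rho}, this gives for any measurable subset $D$ of the box
\begin{equation}\label{eq:first}
\E\sum_{x\in\Crt_\delta}Z\big\{\sigma:(H_N(x)/N,R(\sigma,x))\in D\big\}\le CN\iint_De^{N\Phi(E,q)}\,dE\,dq.
\end{equation}

\section{Mass of bands under $\PP_{u,0}$}\label{sec:mass}

In this section the inverse temperature is a sequence $\beta_N\to\beta$. The quantities $E_*,q_*,z,v$ are those of the limit $\beta$. Set
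\[
Y=Y(x)=\sqrt{(1-z)/\Delta(x)}.
\]

\begin{lem}\label{lem:section}
Let $u/N\to E_*$ and $q=q_N\to q_*$. Under $\PP_{u,0}$ the sequence $L_q$ is uniformly integrable, $L_q-Y\to0$ in probability, and $\E_{u,0}[\Delta|L_q-Y|]\to0$. Moreover there is a random measure $\mathfrak m_q\le\mathfrak n_q$ with
\begin{equation}\label{eq:trunc}
\E_{u,0}(\mathfrak n_q-\mathfrak m_q)(\Sx)\to0,\qquad\E_{u,0}\iint R(\tau,\tau')^2\,d\mathfrak m_q\,d\mathfrak m_q\le C/N.
\end{equation}
\end{lem}

\begin{proof}
We omit the index $q$ and write $\E$ for $\E_{u,0}$. Let $z_N=s^2w(q)^2$, so $z_N\to z<1$. We have $\nu(0)=\nu'(0)=0$ and
\[
\nu''(t)=z_N\big(1+t(1-q^2)/q^2\big)^{p-2}.
\]
For large $N$, $(1-q^2)/q^2\le1/(p-2)$ by Lemma \ref{lem:calc}. Thus $\nu$ is convex on $[-1,1]$, and $\nu''(t)\le z_Ne^t\le z_N(1-t)^{-2}$ on $[0,1)$. Integrating twice,
\begin{equation}\label{eq:RS}
\nu(t)+t+\log(1-t)\le(1-z_N)(t+\log(1-t))\le-(1-z_N)t^2/2.
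\end{equation}

\emph{Step 1: large overlaps.} Fix $\tau_0\in\Sx$ and $\eps>0$. We claim that, for some $c>0$,
\begin{equation}\label{eq:far}
\PP^{q,\tau_0}\big\{\mathfrak n\{\tau:|R(\tau,\tau_0)|\ge\eps\}>e^{-cN}\big\}\to0.
\end{equation}
Let $I\subset[-1,-\eps]\cup[\eps,1]$ be a closed interval of length $\eta>0$. Put $t=\min_{\rho\in I}|\rho|$, $h=\nu'(t)$ and $B=\{\tau:R(\tau,\tau_0)\in I\}$. Let $\zeta$ be an independent standard Gaussian vector in $x^\perp$, and interpolate by $\sqrt\theta X(\tau)+\sqrt{(1-\theta)h}\,\langle\zeta,\tau\rangle$. By Gaussian integration by parts, the $\theta$-derivative of the corresponding free energy on $B$ is $\frac12(\nu(1)-h)$ minus half the mean of $\nu(R)-hR$ over two replicas. Convexity gives $\nu(R)-hR\ge\nu(t)-ht$, so
\[
\frac1N\E\log\int_Be^Xd\mu_x\le\frac1N\E\log\int_Be^{\sqrt h\langle\zeta,\tau\rangle}d\mu_x+\frac12\big(\nu(1)-\nu(t)-h(1-t)\big).
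\]
Apply Laplace's method in the components of $\tau$ along $\tau_0$ and along the part of $\zeta$ orthogonal to $\tau_0$. Up to $o(1)$, the first term on the right is at most
\[
\sup_{\rho\in I,\,r}\Big\{\tfrac12\log(1-\rho^2-r^2)+\sqrt h\,r\Big\}\le\tfrac12\big(\log(1-t)+t+h(1-t)\big).
\]
Here we used $\rho^2\ge t^2$ and $\log y\le\log(1-t)+y/(1-t)-1$. By \eqref{eq:shift}, tilting adds at most $N(\nu(t)+\eta\nu'(1))$ to $X$ on $B$. Therefore
\[
\frac1N\E^{q,\tau_0}\log\mathfrak n(B)\le\tfrac12\big(\nu(t)+t+\log(1-t)\big)+\eta\nu'(1)+o(1).
\]
By \eqref{eq:RS}, this is at most $-(1-z)\eps^2/8$ for small $\eta$ and large $N$. The variance of $\log\mathfrak n(B)$ is at most $N\nu(1)$. A union bound over finitely many intervals proves \eqref{eq:far}.

\emph{Step 2: the truncated second moment.} Choose $\eps$ so that $\nu(t)\le(1+z)t^2/4$ for $|t|\le\eps$ and large $N$. Let $\mathcal G$ be the set of $\tau_0$ with $\mathfrak n\{|R(\cdot,\tau_0)|\ge\eps\}\le e^{-cN}$. Let $\mathfrak m$ be the restriction of $\mathfrak n$ to $\mathcal G$, and $L'=\mathfrak m(\Sx)$. The first claim in \eqref{eq:trunc} is \eqref{eq:far}. For $j=0,2$,
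\[
\E\iint R^j\,d\mathfrak m\,d\mathfrak m\le e^{-cN}+\iint_{|R|<\eps}R^je^{N\nu(R)}\,d\mu_x\,d\mu_x.
\]
Under $\mu_x^{\otimes2}$, the density of $\sqrt NR$ converges to the standard Gaussian density and is at most $Ce^{-(1-4/N)y^2/2}$. By dominated convergence we get the second claim in \eqref{eq:trunc}, and also $\limsup\E L'^2\le(1-z)^{-1/2}=e^v$.

\emph{Step 3: identification of the limit.} Let $\tilde\Delta=\tilde\Delta(\M)$ be the regularized determinant of Lemma \ref{lem:det}, and let $\tilde Y=e^{-v}\tilde\Delta^{-1/2}$. By that lemma, $\tilde Y/Y\to1$ in probability, $\E\tilde Y\to1$ and $\E\tilde Y^2\to e^v$. The shift \eqref{eq:shift} has rank one and size $s^2w(q)\to s^2g$. Hence it multiplies $\tilde\Delta$ by $1-z+o(1)$ in probability, and it keeps all moments bounded. Using \eqref{eq:far},
\[
\E[L'\tilde Y]=\E^{q,\tau_0}[\tilde Y\one_{\tau_0\in\mathcal G}]\to(1-z)^{-1/2}=e^v.
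\]
It follows that $\E(L'-\tilde Y)^2\to0$. So $L-\tilde Y\to0$ in $L^1$, which proves the first two assertions.

Finally, $\E[\Delta L]=\E^{q,\tau_0}\Delta\to(1-z)e^v=e^{-v}$, and $\E[\Delta Y]=e^{-v}\E\Delta^{1/2}\to e^{-v}$. Write $\Delta|L-Y|=\Delta L-\Delta Y+2\Delta(Y-L)_+$. The last term tends to $0$ in probability and is dominated by the uniformly integrable sequence $2\Delta Y$. Thus $\E[\Delta|L-Y|]\to0$.
\end{proof}

Define
\[
\cV_N(u,\eps)=\E_{u,0}Z(\Band(x,\eps))=\int_{q_*-\eps}^{q_*+\eps}k_N(q)e^{N\Lambda(u/N,q)}dq.
\]

\begin{prop}\label{prop:band}
Let $\beta_N=\beta+O(N^{-1/2})$, $u=NE_*+O(\sqrt N)$, $\eps_N\in(0,\delta]$ and $B=\Band(x,\eps_N)$.
\begin{enumerate}
\item $\hat\E_u|Z(B)/\cV_N(u,\eps_N)-Y|\to0$. Under $\hat\PP_u$, $Y$ is uniformly integrable and $\hat\E_uY\to1-z$.
\item Let $\sigma_1,\sigma_2$ be independent samples from $G$ conditioned on $B$. Under $\hat\PP_u$, the sequences $\sqrt N(R(\sigma_1,x)-q_*)$ and $\sqrt N(R(\sigma_1,\sigma_2)-q_*^2)$ are tight.
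\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi_N$ be the probability measure on $[q_*-\eps_N,q_*+\eps_N]$ with density proportional to $k_N(q)e^{N\Lambda(u/N,q)}$. The function $\Lambda(u/N,\cdot)$ is uniformly concave there, and its derivative at $q_*$ is $O(N^{-1/2})$. So $\sqrt N(q-q_*)$ is tight under $\pi_N$. By \eqref{eq:slice}, $Z(B)/\cV_N=\int L_q\,d\pi_N$. Part (1) follows from Lemma \ref{lem:section}, \eqref{eq:bdd} and the convergence of the moments of $\Delta$.

For (2) it suffices to work under $\PP_{u,0}$. Write $\sigma_i=q_ix+\sqrt{1-q_i^2}\,\tau_i$. The law of $(q_i,\tau_i)$ is proportional to $\pi_N(dq)\mathfrak n_q(d\tau)$. The total mass of this measure is $Y+o(1)$, so it is bounded away from $0$ in probability. Since $\E_{u,0}L_q=1$, Markov's inequality shows that $\sqrt N(q_i-q_*)$ is tight.

Next let $\mathfrak m=\int_{|q-q_*|\le N^{-1/4}}\mathfrak m_q\,d\pi_N$. By \eqref{eq:trunc}, it differs from $\int\mathfrak n_q\,d\pi_N$ by a measure of vanishing mean mass. The quantity $\iint R^2d\mathfrak m\,d\mathfrak m$ is the squared Hilbert--Schmidt norm of $N^{-1}\int\tau\tau^Td\mathfrak m$, so it is convex in $\mathfrak m$. By \eqref{eq:trunc} its mean is at most $C/N$. Hence $\sqrt NR(\tau_1,\tau_2)$ is tight. We conclude by $|R(\sigma_1,\sigma_2)-q_1q_2|\le|R(\tau_1,\tau_2)|$.
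\end{proof}

The next lemma converts purity into a statement about two different bands.

\begin{lem}\label{lem:geom}
Let $x,x'\in\SN$, $q,q'\in(0,1)$, and let $P,P'$ be probability measures on $\SN$. Suppose that $\int R(\sigma_1-qx,\sigma_2-qx)^2dP^{\otimes2}\le\eps^4$, and similarly for $P',q',x'$. Then
\[
\int|R(\sigma,\sigma')-qq'R(x,x')|\,dP\otimes P'\le2\eps.
\]
\end{lem}

\begin{proof}
The matrix $N^{-1}\int(\sigma-qx)(\sigma-qx)^TdP$ has Hilbert--Schmidt norm at most $\eps^2$. Thus $\int R(\sigma-qx,y)^2dP\le\eps^2$ for every $y\in\SN$, and likewise for $P'$. Now use $R(\sigma,\sigma')-qq'R(x,x')=R(\sigma-qx,\sigma')+qR(x,\sigma'-q'x')$.
\end{proof}

By Proposition \ref{prop:band}(2), for any fixed $\eps>0$ the Gibbs measure conditioned on $B$ satisfies this hypothesis with $q=q_*$, with $\hat\PP_u$-probability tending to $1$.

\section{Restriction to bands}\label{sec:restr}

Let $\mathcal U_\delta$ be the set of $\sigma\in\SN$ that do not belong to $\Band(x,\delta)$ for any local maximum $x\in\Crt_\delta$.

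\begin{prop}\label{prop:restr}
Let $\beta_N\to\beta>\beta_d$ and $\delta>0$. Let $\mathcal A$ be the sure event if $\beta\le\beta_c$, and the event $\{\max H_N\le NE_0\}$ if $\beta>\beta_c$. There is $c>0$ such that, for large $N$,
\[
\E\big[Z_{N,\beta_N}(\mathcal U_\delta)\one_{\mathcal A}\big]\le e^{N(F-c)}.
\]
\end{prop}

\begin{proof}
Fix $\sigma\in\SN$ and let $\PP_\sigma$ be the law of $H_N+\beta_NNR(\cdot,\sigma)^p$. The left side equals $e^{N\beta_N^2/2}\PP_\sigma(\{\sigma\in\mathcal U_\delta\}\cap\mathcal A)$. We must bound this probability by $e^{N(F-\beta^2/2-c)}$. By the Borell--TIS inequality we may restrict to the event $\max|H_N|\le KN$, for a large constant $K$. On a great circle, $H_N/N$ is a trigonometric polynomial of degree at most $p$ in the angle. By Bernstein's inequality, its $j$-th derivative is then bounded by $p^jK$.

Write $q=q_*$ and $\Gamma=\{x\in\SN:R(x,\sigma)=q\}$. For $x\in\Gamma$ set
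\[
\tau=\frac{\sigma-qx}{\sqrt{1-q^2}}\in\Sx,\qquad E=\frac{H_N(x)}N,\qquad\lambda=R(\nabla H_N(x),\tau).
\]
The tangent space of $\Gamma$ at $x$ is $T=\{x,\tau\}^\perp$. Call $x$ a \emph{summit} if it is a local maximum of $H_N|_\Gamma$. A summit always exists, and it satisfies $\nabla H_N(x)=\lambda\tau$. Let $d=(pE_*-2s)/2>0$. For a small $\eta>0$ chosen below, call a summit \emph{good} if
\begin{equation}\label{eq:good}
|E-E_*|\le\eta,\qquad|\lambda|\le\eta,\qquad\lambda_{\max}(\M(x))\le2s+d.
\end{equation}

\emph{Step 1: if there is a good summit $x$, then $\sigma\notin\mathcal U_\delta$.} Choose $0<\theta_0\le\min\{1,\delta,d/(2p^3K)\}$ and then $\eta<\min\{\delta/2,d/(2p),d\theta_0/6\}$. We have $\nabla^2H_N(x)\preceq(2s+d-pE)\mathbf I\preceq-(d/2)\mathbf I$. By Taylor's formula, at a point $y$ making an angle $\theta\le\theta_0$ with $x$,
\[
N^{-1}(H_N(y)-H_N(x))\le\eta\theta-\tfrac14d\theta^2+\tfrac16p^3K\theta^3\le\eta\theta-\tfrac16d\theta^2.
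\]
This is negative at $\theta=\theta_0$. So the maximum of $H_N$ on the cap of angle $\theta_0$ around $x$ is attained at an interior point $x'$. It is a local maximum of $H_N$, with $|H_N(x')/N-E_*|\le2\eta\le\delta$ and $|R(\sigma,x')-q|\le\theta_0\le\delta$.

\emph{Step 2: the Kac--Rice exponent of summits.} The set $\Gamma$ is a sphere centered at $q\sigma$, and the Euclidean gradient of $H_N$ at $x$ is $pEx+\nabla H_N(x)$. Therefore the Hessian of $H_N|_\Gamma$ at $x$ is $\M|_T-a$, where
\[
a=a(E,\lambda)=pE-\frac{q\lambda}{\sqrt{1-q^2}}.
\]
By \eqref{eq:laws}, the following are independent under $\PP_\sigma$:
\[
E\sim\cN(\beta_Nq^p,1/N),\qquad\lambda\sim\cN\big(p\beta_Nq^{p-1}\sqrt{1-q^2},\,p/N\big),\qquad\nabla H_N(x)|_T\sim\cN(0,p\mathbf I),
\]
and the matrix $\M$, which is $\mathrm{GOE}_1$ shifted by $s^2(g+o(1))\tau\tau^T/N$. In particular $\M|_T\sim\mathrm{GOE}_2$. Let $\varphi_N$ be the density of $(E,\lambda)$. By the Kac--Rice formula on $\Gamma$, the mean number of summits with $(E,\lambda)\in D$ is at most
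\begin{equation}\label{eq:summits}
\mathrm{Vol}(\Gamma)(2\pi p)^{-(N-2)/2}\iint_D\varphi_N(E,\lambda)\,\E_\sigma\big[|\det(\M|_T-a)|\,\one\{\M|_T\preceq a\}\big]\,dE\,d\lambda.
\end{equation}
We only need $D$ inside the compact set $|E|\le K$, $|\lambda|\le pK$. By Cauchy--Schwarz and Lemma \ref{lem:det}(4), the expectation is at most $e^{N(\omega(a)+o(1))}\PP\{\M|_T\preceq a\}^{1/2}$. For each $\eps>0$, the last factor is at most $e^{-cN^2}$ on $a\le2s-\eps$. Since $\omega$ is continuous, for compact $D$ the exponential rate of \eqref{eq:summits} is at most the supremum over $D\cap\{a\ge2s\}$ of
\[
\Psi(E,\lambda)=\frac12+\frac12\log\frac{1-q^2}p-\frac{(E-\beta q^p)^2}2-\frac{(\lambda-p\beta q^{p-1}\sqrt{1-q^2})^2}{2p}+\omega(a(E,\lambda)).
\]

\emph{Step 3: concavity.} Expanding the squares gives $\Psi(E,0)=\Phi(E,q)-\beta^2/2$ for $E>E_\infty$. Also, by \eqref{eq:qstar},
\[
\partial_\lambda\Psi(E_*,0)=\frac q{\sqrt{1-q^2}}\,(w(q)-g)=0.
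\]
The function $\omega(a(E,\lambda))$ is concave on the half-plane $\{a\ge2s\}$, which contains $(E_*,0)$ in its interior. On this half-plane we thus have
\[
\Psi(E,\lambda)\le F-\frac{\beta^2}2+\gamma(E-E_*)-\frac{(E-E_*)^2}2-\frac{\lambda^2}{2p}.
\]
The term $\gamma(E-E_*)$ may be dropped. Indeed, if $\beta\le\beta_c$ then $\gamma=0$. If $\beta>\beta_c$ then $\gamma>0$, and on $\mathcal A$ we have $E\le E_0=E_*$, so we only count summits with $E\le E_*$.

Consequently, the summits violating one of the first two conditions in \eqref{eq:good} have exponential rate at most $F-\beta^2/2-\eta^2/(2p)$. To count those violating the third, insert the indicator of $\{\lambda_{\max}(\M)>2s+d\}$ in \eqref{eq:summits}. This event has probability at most $e^{-cN}$, by Lemma \ref{lem:det}(3) and Gaussian concentration. By Cauchy--Schwarz, the rate is then at most $F-\beta^2/2-c/2$. By Step 1, on $\{\sigma\in\mathcal U_\delta\}$ there is a summit that is not good. Markov's inequality completes the proof.
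\end{proof}

\section{Proofs of Theorems \ref{thm:low}, \ref{thm:FE}(1) and \ref{thm:chaos}}\label{sec:low}

Throughout this section $\beta>\beta_c$, so $E_*=E_0$. By Theorems \ref{thm:pairs} and \ref{thm:SZ}, for any $\eps,A>0$ the following holds w.h.p.:
\begin{equation}\label{eq:orth}
|R(x,x')|\le\eps\quad\text{for all }x\ne\pm x'\text{ in }\Crt([m_N-A,\infty)).
\end{equation}
A common point of the $\delta'$-bands around such $x$ and $x'$ would give $2(q_*-\delta')\le\sqrt{2+2\eps}$. Since $q_*^2>1/2$, these bands are disjoint when $\eps$ and $\delta'$ are small.

\begin{lem}\label{lem:marked}
For every $k$, $(H_N(x_i)-m_N,\Delta(x_i))_{i\le k}$ converges in law to $(\eta_i,\Delta_i)_{i\le k}$.
\end{lem}

\begin{proof}
Let $\Xi_N=\sum_{i\ge1}\delta_{(H_N(x_i)-m_N,\Delta(x_i))}$, keeping the points with $H_N(x_i)>NE_\infty$. By \eqref{eq:KR}, the mean number of points with first coordinate in a bounded interval is bounded, and their second coordinates are tight in $(0,\infty)$. Let $\Xi$ be a subsequential limit, and let $\Pi=e^{-c_py}dy\otimes\mathcal L_{E_0}$.

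Take functions $h_i(y)f_i(\Delta)$, $i\le j$, with $h_i\ge0$ continuous of compact support and $f_i$ continuous with values in $[0,1]$. On the event \eqref{eq:orth}, the sum of their product over $j$-tuples of distinct points of $\Xi_N$ equals $\iota^{-j}$ times the sum in Lemma \ref{lem:multi}. By that lemma and Fatou's lemma, the corresponding factorial moment of $\Xi$ is at most $\prod_i\int h_if_i\,d\Pi$.

By Theorem \ref{thm:SZ}, equality holds when all $f_i=1$. Writing $1=f_i+(1-f_i)$ expresses this equality as a sum of $2^j$ of the above inequalities. So each of them is an equality. Thus $\Xi$ has the factorial moment measures of the Poisson process of intensity $\Pi$, and these determine its law. Since $\max H_N-m_N$ is tight, the lemma follows.
\end{proof}

\begin{lem}\label{lem:tail}
Let $\mathcal T=\bigcup_{x\in\Crt([m_N-A,\infty))}\Band(x,KN^{-1/2})$. For every $\eps>0$,
\[
\lim_{A,K\to\infty}\limsup_{N\to\infty}\PP\{Z(\SN\setminus\mathcal T)>\eps V_N\}=0.
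\]
\end{lem}

\begin{proof}
By Theorem \ref{thm:SZ} we may assume $\max H_N\le m_N+A_0$, for a large fixed $A_0$. In particular $\max H_N\le NE_0$. Since $\log V_N=NF+O(\log N)$, Proposition \ref{prop:restr} shows that $Z(\mathcal U_\delta)/V_N\to0$ in probability.

A point outside $\mathcal T\cup\mathcal U_\delta$ lies in $\Band(x,\delta)$ for some $x\in\Crt_\delta$. The coordinates $y=H_N(x)-m_N$ and $t=\sqrt N(R(\sigma,x)-q_*)$ then lie in
\[
D=\{y\le A_0\}\cap(\{y<-A\}\cup\{|t|>K\}).
\]
We have $\partial_q\Phi(m_N/N,q_*)=O(N^{-1}\log N)$. By the choice of $\delta$, it follows that in the box
\[
N\Phi\Big(\frac{m_N+y}N,q_*+\frac t{\sqrt N}\Big)\le N\Phi\Big(\frac{m_N}N,q_*\Big)+\max\Big\{\frac{\gamma y}2,2\gamma y\Big\}-ct^2+o(1).
\]
Also $N\Theta(m_N/N)=\frac12\log N+O(1)$, so $V_N$ is of order $N^{-1/2}e^{N\Phi(m_N/N,q_*)}$. By \eqref{eq:first}, the mean mass of these points is at most $CV_N\iint_De^{\max\{\gamma y/2,2\gamma y\}-ct^2}dy\,dt$. The integral tends to $0$ as $A,K\to\infty$.
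\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FE}(1)]
Let $\eps_N\to0$ with $\eps_N\sqrt N\to\infty$. By Laplace's method and Lemma \ref{lem:calc}(1), locally uniformly in $y$,
\[
\cV_N(m_N+y,\eps_N)\sim(1-z)^{-1/2}V_Ne^{\beta q_*^py}.
\]
Apply Proposition \ref{prop:band}(1) and \eqref{eq:KR} on $[m_N-A,m_N+A]$, and then let $A\to\infty$. For each fixed $i$ we obtain, in probability,
\begin{equation}\label{eq:weight}
Z(\Band(x_i,\eps_N))/V_N-e^{\beta q_*^p(H_N(x_i)-m_N)}\Delta(x_i)^{-1/2}\to0.
\end{equation}
The bands with $i\in[k]$ are disjoint w.h.p. By Theorem \ref{thm:SZ} their union contains $\mathcal T$ with probability close to $1$, if $k$ is large in terms of $A$. Lemmas \ref{lem:marked} and \ref{lem:tail} therefore give
\begin{equation}\label{eq:S}
Z/V_N\longrightarrow S=\iota\sum_{i\ge1}e^{\beta q_*^p\eta_i}\Delta_i^{-1/2}\quad\text{in law.}
\end{equation}
By the mapping theorem, the terms of this series form a Poisson process on $(0,\infty)$ with intensity $c_p^{-1}\E[\Delta_1^{-m/2}]\,mr^{-m-1}dr$. As $m<1$, the series converges. Since $\E\Delta_1^{-m/2}=(1-z)^{m(3-m)/4}$, Campbell's formula gives the stated Laplace transform.
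\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Part (1) follows from Lemma \ref{lem:tail}, Theorem \ref{thm:SZ} and \eqref{eq:S}, because $S>0$. For part (2), take any $K'_N\to\infty$. By Proposition \ref{prop:band}(2) and \eqref{eq:KR}, the sum over $x\in\Crt([m_N-A,m_N+A])$ of the conditional Gibbs probabilities of $\{|R(\sigma,\sigma')-q_*^2|>K'_NN^{-1/2}\}$ has vanishing mean. Now let $A\to\infty$. For even $p$ the statement about $x_{-i}$ follows by reflection. In the same way, $G^{K,i}$ satisfies the hypothesis of Lemma \ref{lem:geom} w.h.p. That lemma and \eqref{eq:orth} give part (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
The variables in Lemma \ref{lem:marked} do not depend on $\beta$. Hence \eqref{eq:weight} and \eqref{eq:S} hold jointly for finitely many temperatures, which gives the convergence of the masses. The ranked normalized points of a Poisson process of intensity $Cr^{-m-1}dr$ have the law $PD(m,0)$ by definition.

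Sample $\sigma$ from the band of $x_i$ at $\beta_1$, and $\sigma'$ from the band of $x_j$ at $\beta_2$. By Lemma \ref{lem:geom}, $R(\sigma,\sigma')-q_{12}R(x_i,x_j)\to0$ in probability. By \eqref{eq:orth}, the overlap therefore tends to $\pm q_{12}$ if $j=\pm i$, and to $0$ otherwise. Sum over $i,j\in[k]$ and let $k\to\infty$.
\end{proof}

\section{Proofs of Theorem \ref{thm:mid}, Corollary \ref{cor:shatter} and Theorem \ref{thm:FE}(2)}\label{sec:mid}

Let $\beta_d<\beta\le\beta_c$. We work at $\beta_N=\beta+tN^{-1/2}$, so that $\E Z=e^{N\beta_N^2/2}$. By Lemma \ref{lem:calc}, the corresponding function $\Phi$ has maximum $\beta_N^2/2$ on the box, attained at energy
\[
\bar E_N=\bar E(\beta_N)=E_*+tq_*^pN^{-1/2}+o(N^{-1/2}).
\]

\subsection{The first moment}
Put $W(x)=Z(\Band(x,\delta))/\E Z$, and consider the measure
\[
\kappa_N(du)=\rho_N(u)\cV_N(u,\delta)\,du/\E Z\qquad\text{on }|u/N-E_*|\le\delta.
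\]
Apply Laplace's method in $(E,q)$, using \eqref{eq:slice}, \eqref{eq:rho} and Lemma \ref{lem:calc}(3). The total mass of $(1-z)\kappa_N$ tends to
\[
(1-z)\cdot g\sqrt{\frac p{\pi(1-z)}}\cdot\frac{b^{-3/2}}{\sqrt{2\pi}}\cdot2\pi\Big(\frac{2(1-z)}{b^2}\Big)^{-1/2}=g\sqrt{\frac pb}=1.
\]
More precisely, in the variable $(u-N\bar E_N)/\sqrt N$ the density of $(1-z)\kappa_N$ converges locally uniformly, and in $L^1$, to that of $\cN(0,\varsigma^2)$. The variance is $|\partial_q^2\Phi|$ divided by the determinant of the Hessian, that is, $\varsigma^2=1-pb/2$. Comparing with \eqref{eq:rho}, we see that for $u=NE_*+O(\sqrt N)$,
\begin{equation}\label{eq:Vsize}
\log\big(\cV_N(u,\delta)/\E Z\big)=-N\Theta(u/N)+O(1).
\end{equation}
By \eqref{eq:KR}, \eqref{eq:bdd} and Proposition \ref{prop:band}(1), for any interval $J\subset\mathbb R$,
\begin{equation}\label{eq:meanW}
\E\sum_{x\in\Crt_\delta}W(x)\one\{H_N(x)\in N\bar E_N+\sqrt NJ\}\to\PP\{\cN(0,\varsigma^2)\in J\}.
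\end{equation}

Let $n(\sigma)$ be the number of $x\in\Crt_\delta$ with $\sigma\in\Band(x,\delta)$. Then $|n-1|\le n-1+2\cdot\one_{\mathcal U_\delta}$. By \eqref{eq:meanW} with $J=\mathbb R$ and Proposition \ref{prop:restr},
\begin{equation}\label{eq:unique}
\frac1{\E Z}\,\E\int|n-1|e^{\beta_NH_N}d\mu_N\to0,\qquad\text{and hence}\qquad\E\Big|\frac Z{\E Z}-\sum_{x\in\Crt_\delta}W(x)\Big|\to0.
\end{equation}

\subsection{A law of large numbers}

\begin{lem}\label{lem:LLN}
Let $J$ be a compact interval and $I_N=N\bar E_N+\sqrt NJ$. If $\beta=\beta_c$, assume $\max J<-tq_*^p$. Then, for every $\eps>0$, in probability,
\[
\sum_{x\in\Crt(I_N)}W(x)\to\PP\{\cN(0,\varsigma^2)\in J\},\qquad\sum_{x,x'\in\Crt(I_N)}W(x)W(x')\one\{|R(x,x')|>\eps\}\to0.
\]
\end{lem}

\begin{proof}
Let $W_T(x)=\cV_N(H_N(x),\delta)\min\{Y(x),T\}/\E Z$. By Proposition \ref{prop:band}(1),
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\E\sum_{x\in\Crt(I_N)}|W(x)-W_T(x)|=0.
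\]
In view of \eqref{eq:meanW}, it suffices to prove two facts for fixed $T$ and small $\eps$: the variance of $\sum_xW_T(x)$ tends to $0$, and so does the mean of $\sum W_T(x)W_T(x')$ over pairs with $|R|>\eps$.

For $u\in I_N$ we have $N\Theta(u/N)=N\Theta(E_*)+O(\sqrt N)$, and $N\Theta(u/N)\ge c\sqrt N$ by the assumption on $J$. By \eqref{eq:Vsize}, the pairs $x'=\pm x$ contribute at most $CTe^{-c\sqrt N}$ to the second moment. By \eqref{eq:Vsize} and Theorem \ref{thm:pairs}, the pairs with $\eps<|R|<1$ contribute at most $T^2e^{-cN+O(\sqrt N)}$. By Lemma \ref{lem:multi} with $k=2$, the pairs with $|R|\le\eps$ contribute $(\E\sum_xW_T(x))^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FE}(2)]
Take $\beta=\beta_c$. W.h.p.\ there is no critical value above $NE_0=N\bar E_N-\sqrt N(tq_c^p+o(1))$. Let $J$ increase to $(-\infty,-tq_c^p)$ in Lemma \ref{lem:LLN}, and bound the remaining critical points below $NE_0$ by \eqref{eq:meanW}. Then \eqref{eq:unique} gives $Z/\E Z\to\PP\{\cN(0,\varsigma^2)<-tq_c^p\}$ in probability.
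\end{proof}

From now on $t=0$. For $\beta<\beta_c$, the same argument with $J\uparrow\mathbb R$ gives $Z/\E Z\to1$. So for all $\beta\in(\beta_d,\beta_c]$, w.h.p.
\begin{equation}\label{eq:Zlow}
\tfrac13\E Z\le Z\le2\E Z.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mid}]
By \eqref{eq:Zlow}, \eqref{eq:unique} and Proposition \ref{prop:restr}, the Gibbs mass of $\{n\ne1\}\cup\mathcal U_\delta$ tends to $0$. Thus $x(\sigma)$ exists, is unique and is a local maximum, w.h.p. The first two tightness claims follow from \eqref{eq:first} and \eqref{eq:Zlow}, since $\Phi-\beta^2/2$ is bounded above on the box by a negative definite quadratic form centered at $(E_*,q_*)$.

Let $f(x,H_N)\in[0,1]$ be rotation invariant. By \eqref{eq:Zlow} and \eqref{eq:KR},
\[
\E f(x(\sigma),H_N)\le o(1)+3\,\E\sum_{x\in\Crt_\delta}W(x)f(x,H_N)=o(1)+3\int\hat\E_u\Big[\frac{Z(\Band(x,\delta))}{\cV_N(u,\delta)}f\Big]\kappa_N(du).
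\]
The ratio in the brackets is uniformly integrable by Proposition \ref{prop:band}(1). Therefore, if $\hat\E_uf\to0$ whenever $u=NE_*+O(\sqrt N)$, then the middle and left terms tend to $0$. This transfers tightness from $\hat\PP_u$ to the law seen from $x(\sigma)$. Part (2) now follows from Proposition \ref{prop:band}(2). The logarithm of $Z(\Band(x,\delta))/\cV_N$ is tight by Proposition \ref{prop:band}(1). With \eqref{eq:Vsize} and \eqref{eq:Zlow}, this gives the third tightness claim in part (1).

For part (3), let $J$ increase as above in the second assertion of Lemma \ref{lem:LLN}. The total weight $\sum W(x)W(x')$ of the pairs in $\Crt_\delta$ with $|R(x,x')|>\eps$ then tends to $0$ in probability. Hence $R(x(\sigma),x(\sigma'))\to0$. By the transfer just proved, the bands whose conditional Gibbs measure violates the hypothesis of Lemma \ref{lem:geom} also have vanishing total weight. Apply that lemma to the remaining pairs of bands, and recall that $\sum_{x\in\Crt_\delta}G(\Band(x,\delta))\to1$. This gives $R(\sigma,\sigma')\to0$.
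\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shatter}]
Let $\eta=\Theta(E_*)/4>0$, so that $\Lambda(E_*,q_*)=\beta^2/2-4\eta$. Call $B=\Band(x,\delta)$ \emph{heavy} if $Z(B)>e^{-\eta N}\E Z$. We first show that heavy bands are negligible.

For $u=NE_*$, Markov's inequality shows that the event $\{Z(B)>e^{-3\eta N}\E Z\}$ has vanishing probability under $\PP_{u,0}$. Since $L_{q_*}$ is uniformly integrable, the same holds under $\PP^{q_*,\tau}$. Moving $(u/N,q)$ in the box changes the mean of $\beta H_N$ under $\PP^{q,\tau}$ by at most $C\delta N$, uniformly on $\SN$, and it does not change the covariance. Here $C$ is independent of $\delta$, and we take $C\delta\le\eta$. By Gaussian concentration of $\log Z(B)$, we get $\PP^{q,\tau}\{B\text{ is heavy}\}\le e^{-cN}$ throughout the box. By \eqref{eq:slice}, \eqref{eq:KR} and Cauchy--Schwarz with $\E^{q,\tau}\Delta^2\le C$, the heavy bands centered in $\Crt_\delta$ have total mean mass at most $Ce^{-cN/2}\E Z$.

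Remove from $\SN$ these heavy bands, the set $\mathcal U_{\delta/2}$, and the shells $\Band(x,\delta)\setminus\Band(x,\delta/2)$ for $x\in\Crt_\delta$. By Proposition \ref{prop:restr}, \eqref{eq:first} and \eqref{eq:Zlow}, the removed Gibbs mass is exponentially small w.h.p. Label each remaining $\sigma$ by the nonempty set $\{x\in\Crt_\delta:\sigma\in\Band(x,\delta/2)\}$. Let the $\mathcal S_j$ be the classes of points with equal labels. Each class lies in a band that is not heavy. If $x$ belongs to the label of $\sigma$ but not to that of $\sigma'$, then $\sigma'\notin\Band(x,\delta)$. So $|R(\sigma-\sigma',x)|>\delta/2$, and $\|\sigma-\sigma'\|>\delta\sqrt N/2$.
\end{proof}

\section{Concluding remarks}

\subsection*{The dynamical temperature}
As $\beta\downarrow\beta_d$, we have $E_*\downarrow E_\infty$ and $z\uparrow1$, so the Hessians at the centers lose their spectral gap. We prove nothing for $\beta\le\beta_d$. In that range Kim \cite{Kim} showed that the bands around critical points with a fixed overlap $q^2>(p-2)/(p-1)$ carry an exponentially small mass. So a decomposition of the present kind, in which $q_*^2>(p-2)/(p-1)$, does not continue past $\beta_d$.

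\subsection*{Notions of shattering}
By \eqref{eq:unique}, for $\beta\in(\beta_d,\beta_c]$ the intersections of the bands have negligible Gibbs mass. We do not claim that the full bands are pairwise disjoint, as the definition in \cite{BJ} requires. Corollary \ref{cor:shatter} separates them after removing an exponentially small mass.

\subsection*{Detection of a spiked tensor}
The total variation distance between the null and the spiked laws equals $\E(1-Z/\E Z)_+$. Theorem \ref{thm:FE}(2) therefore gives its limit throughout the critical window. At the threshold the limit is $1/2$.

\section*{Appendix: the Kac--Rice formula and related auxiliary results}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Fix $E>E_\infty$. Here $g=g(E)$, $z=z(E)$, $v=-\frac12\log(1-z)$ and $d=(pE-2s)/2$. Let $a_N\to pE$ and $\ell(\lambda)=\log\max\{|a_N-\lambda|,d\}$. For a symmetric matrix $\mathbf A$ of size $N-k$, define
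\[
\tilde\Delta(\mathbf A)=g^{-k}\exp\{\tr\ell(\mathbf A)-N\omega(a_N)\}.
\]
This is at least $g^{-k}e^{-N\omega(a_N)}|\det(a_N-\mathbf A)|$, with equality if $\lambda_{\max}(\mathbf A)\le a_N-d$.

\begin{lem}\label{lem:det}
Fix $k\ge1$ and let $\mathbf A\sim\mathrm{GOE}_k$.
\begin{enumerate}
\item $\log\tilde\Delta(\mathbf A)$ converges in law to $\cN(-v,4v)$, and $\E\tilde\Delta(\mathbf A)^r$ converges to the corresponding moment for every real $r$.
\item For symmetric $\mathbf B$, $|\log\tilde\Delta(\mathbf A+\mathbf B)-\log\tilde\Delta(\mathbf A)|\le d^{-1}\|\mathbf B\|_1$, where $\|\cdot\|_1$ is the trace norm.
\item Let $e$ be a unit vector and $\theta_N\to s^2g$. Then, in probability, $\lambda_{\max}(\mathbf A+\theta_Nee^T)\to2s$ and $\tilde\Delta(\mathbf A+\theta_Nee^T)/\tilde\Delta(\mathbf A)\to1-z$.
\item $(\E\det(a-\mathbf A)^2)^{1/2}\le e^{N(\omega(a)+o(1))}$, locally uniformly in $a\in\mathbb R$.
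\end{enumerate}
\end{lem}

\begin{proof}
With $n=N-k$, the matrix $\mathbf A$ has the law of $s\sqrt{n/N}\,\mathbf W_n$. Since $a_N\omega'(a_N)\to1+z$,
\[
n\int\log\big(a_N-s\sqrt{n/N}\,\lambda\big)\varrho(d\lambda)=n\omega(a_N)+\tfrac12kz+o(1)=N\omega(a_N)+k\log g+o(1).
\]
So the convergence in law follows from Theorem \ref{thm:CLT}. As a function of the underlying standard Gaussians, $\tr\ell(\mathbf A)$ is Lipschitz with constant $\sqrt2s/d$ \cite[Lemma 2.3.1]{AGZ}. It thus has uniformly sub-Gaussian tails around its median, which proves (1). Part (2) follows from Lidskii's inequality.

For (3), let $a>2s$. We have $\det(a-\mathbf A-\theta ee^T)=\det(a-\mathbf A)(1-\theta\langle e,(a-\mathbf A)^{-1}e\rangle)$. By orthogonal invariance, the last factor tends to $1-s^2g\,\omega'(a)$. This is positive, because $sg<1$ and $s\omega'(a)<1$. By interlacing, w.h.p.\ at most one eigenvalue of the perturbed matrix exceeds $a$, and positivity shows that none does. Taking $a=a_N$ gives the limit $1-s^2g^2=1-z$.

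For (4), let $\ell_\eps=\log\max\{|a-\cdot|,\eps\}$. By concentration, the left side is at most $\exp\{\E\tr\ell_\eps(\mathbf A)+O(\eps^{-2})\}$. By Wigner's theorem and the boundedness of the semicircle density, $N^{-1}\E\tr\ell_\eps(\mathbf A)\le\omega(a)+C\eps+o(1)$, locally uniformly in $a$. Let $\eps\to0$.
\end{proof}

\begin{lem}\label{lem:multi}
Fix $k\ge2$ and let $\eps>0$ be small enough in terms of $k,p,E$. Let $I_N$ be intervals with $\sup_{u\in I_N}|u/N-E|\to0$. Let $h_i\ge0$ be bounded Borel functions supported in $I_N$, which may depend on $N$, and let $f_i\ge0$ be fixed bounded continuous functions. Then
\[
\E\sum\prod_{i=1}^kh_i(H_N(y_i))f_i(\Delta(y_i))=\Big(\prod_{i=1}^k\int f_i\,d\mathcal L_E+o(1)\Big)\prod_{i=1}^k\int h_i\rho_N\,du,
\]
where the sum is over $k$-tuples of critical points with $r:=\max_{i\ne j}|R(y_i,y_j)|\le\eps$.
\end{lem}

\begin{proof}
Let $\varphi_{\mathbf y}(\mathbf u)$ be the joint density of the values and gradients at $y_1,\dots,y_k$, evaluated at values $u_i$ and zero gradients. Let $\E_{\mathbf y,\mathbf u}$ be the corresponding conditional expectation, and let $\varphi(u)$ be the density for one point. By the Kac--Rice formula on $\SN^k$, it suffices to show that, whenever all $u_i/N\to E$,
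\begin{equation}\label{eq:multi}
\int_{r\le\eps}\frac{\varphi_{\mathbf y}(\mathbf u)}{\prod_i\varphi(u_i)}\cdot\frac{\E_{\mathbf y,\mathbf u}\prod_i\Delta(y_i)f_i(\Delta(y_i))}{\prod_i\E_{u_i,0}\Delta}\,d\mu_N^{\otimes k}(\mathbf y)\to\prod_i\int f_i\,d\mathcal L_E.
\end{equation}

Choose orthonormal coordinates in which the $y_i$ span $\mathbb R^k$ and $\hat y_i=y_i/\sqrt N=e_i+O(r)$. For $\alpha\in\mathbb R^k$ and $\xi\in\mathbb R^{N-k}$, expand in powers of $\xi$:
\[
N^{-1/2}H_N(\sqrt N(\alpha+\xi))=P(\alpha)+\langle Q(\alpha),\xi\rangle+\tfrac12\langle\xi,A(\alpha)\xi\rangle+\cdots.
\]
The polynomials $P$, $Q_l$ and $A_{ll'}$, $l\le l'$, are independent. Their covariances are $\langle\alpha,\alpha'\rangle^p$, $p\langle\alpha,\alpha'\rangle^{p-1}$ and $(1+\delta_{ll'})s^2\langle\alpha,\alpha'\rangle^{p-2}$, respectively. Let $D_i$ denote differentiation at $\hat y_i$ along $\mathbb R^k\cap\hat y_i^\perp$, in an orthonormal basis of the form $e_j+O(r)$, $j\ne i$. Then $H_N(y_i)=\sqrt NP(\hat y_i)$, $\nabla H_N(y_i)=(D_iP,Q(\hat y_i))$, and
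\[
\M(y_i)=\begin{pmatrix}\mathbf C_i&\mathbf B_i^T\\ \mathbf B_i&\mathbf A_i\end{pmatrix}=\frac1{\sqrt N}\begin{pmatrix}D_i^2P&(D_iQ)^T\\ D_iQ&A(\hat y_i)\end{pmatrix}.
\]
Write $R_{ij}=R(y_i,y_j)$.

\emph{The density.} At $r=0$, the variables $P(\hat y_i)$ and $D_iP$ are the coefficients of the monomials $\alpha_i^p$ and $\alpha_i^{p-1}\alpha_j$, $j\ne i$. These monomials are distinct because $p\ge3$, so the variables are independent. In general their covariance matrix differs from the one at $r=0$ by $O(r)$. Two different values have covariance $O(r^3)$, and a value and a derivative have covariance $O(r^2)$. Hence the covariance of the values given the derivatives is $\mathbf I+O(r^3)$. The values are evaluated at $u_i/\sqrt N=O(\sqrt N)$. The variables $Q(\hat y_i)$ contribute to the ratio of densities the factor $\det(R_{ij}^{p-1})^{-(N-k)/2}=e^{O(Nr^4)}$. Altogether,
\[
\varphi_{\mathbf y}(\mathbf u)\Big/\prod_i\varphi(u_i)=e^{O(r)+O(Nr^3)}.
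\]
Since $\mu_N^{\otimes k}\{r>t\}\le k^2e^{-Nt^2/2}$, for small $\eps$ this ratio is uniformly integrable on $\{r\le\eps\}$, and it tends to $1$ in $\mu_N^{\otimes k}$-probability. It remains to show that the second ratio in \eqref{eq:multi} is bounded on $\{r\le\eps\}$, and has the claimed limit when $r\to0$.

\emph{The blocks.} The conditioning does not affect the $\mathbf A_i$. They have law $\mathrm{GOE}_k$ and correlation matrix $\Sigma=(R_{ij}^{p-2})$, and they are independent of the other blocks.

At $r=0$, $D_iQ$ consists of the coefficients of $\alpha_i^{p-2}\alpha_j$, $j\ne i$. These monomials are not pure powers, so $D_iQ$ is independent of all $Q(\hat y_l)$. Thus, conditionally, $\mathbf B_i$ has i.i.d.\ centered Gaussian rows with covariance $(s^2\mathbf I+O(r))/N$.

Likewise, at $r=0$ the matrix $D_i^2P$ is independent of the values $P(\hat y_l)$. Its regression coefficients on these values are therefore $O(r)$. The derivatives are conditioned to vanish. So the entries of $\mathbf C_i$ have conditional mean $O(r)$ and variance $O(1/N)$.

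The matrix $\M(y_i)-\mathrm{diag}(0,\mathbf A_i)$ has rank at most $2k$, and by the above its trace norm has bounded exponential moments. Parts (1) and (2) of Lemma \ref{lem:det}, with $a_N=pu_i/N$, show that all positive moments of $\Delta(y_i)$ are bounded on $\{r\le\eps\}$.

\emph{The limit.} Let $r\to0$ and $a_i=pu_i/N$. In probability, the Schur complement satisfies
\[
a_i-\mathbf C_i-\mathbf B_i^T(a_i-\mathbf A_i)^{-1}\mathbf B_i\to(pE-s^2g)\mathbf I_{k-1}=g^{-1}\mathbf I_{k-1}.
\]
Hence $\Delta(y_i)/\tilde\Delta(\mathbf A_i)\to1$ in probability. Write $\mathbf A_i=\sum_j(\Sigma^{1/2})_{ij}\mathbf A_j'$ with independent $\mathbf A'_j\sim\mathrm{GOE}_k$. The pair $(\mathbf A_i,\mathbf A_i')$ has correlation $(\Sigma^{1/2})_{ii}\to1$.

For standard Gaussian vectors $X,X'$ with correlation $\theta$, the Hermite expansion gives $\E(f(X)-f(X'))^2\le2(1-\theta)\E\|\nabla f(X)\|^2$. Applying this to $\tr\ell$ yields $\tilde\Delta(\mathbf A_i)/\tilde\Delta(\mathbf A_i')\to1$ in probability. So the $\Delta(y_i)$ converge jointly to independent copies of $e^{\cN(-v,4v)}$. The size-biased version of this law is $\mathcal L_E$, and the moment bounds give \eqref{eq:multi}.
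\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} G.~W. Anderson, A.~Guionnet and O.~Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{ABC} A.~Auffinger, G.~Ben Arous and J.~\v Cern\'y. Random matrices and complexity of spin glasses. \emph{Comm. Pure Appl. Math.} 66, 2013.
\bibitem{AES} A.~Auffinger, A.~El Alaoui and M.~Sellke. On the discontinuous breaking of replica symmetry and shattering in mean-field spin glasses. Preprint, 2025.
\bibitem{AW} J.-M. Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BY} Z.~D. Bai and J.~Yao. On the convergence of the spectral empirical process of Wigner matrices. \emph{Bernoulli} 11, 2005.
\bibitem{BL} J.~Baik and J.~O. Lee. Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model. \emph{J. Stat. Phys.} 165, 2016.
\bibitem{BCNS} D.~Belius, J.~\v Cern\'y, S.~Nakajima and M.~Schmidt. Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field. \emph{J. Stat. Phys.} 186, 2022.
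\bibitem{BJ} G.~Ben Arous and A.~Jagannath. Shattering versus metastability in spin glasses. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{BMMN} G.~Ben Arous, S.~Mei, A.~Montanari and M.~Nica. The landscape of the spiked tensor model. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem{BSZ} G.~Ben Arous, E.~Subag and O.~Zeitouni. Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{BKL} A.~Bovier, I.~Kurkova and M.~L\"owe. Fluctuations of the free energy in the REM and the $p$-spin SK models. \emph{Ann. Probab.} 30, 2002.
\bibitem{Chen} W.-K. Chen. The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{CHS} A.~Crisanti, H.~Horner and H.-J. Sommers. The spherical $p$-spin interaction spin-glass model: the dynamics. \emph{Z. Phys. B} 92, 1993.
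\bibitem{CS} A.~Crisanti and H.-J. Sommers. Thouless--Anderson--Palmer approach to the spherical $p$-spin spin glass model. \emph{J. Phys. I France} 5, 1995.
\bibitem{EK} A.~El Alaoui and F.~Krzakala. Estimation in the spiked Wigner model: a short proof of the replica formula. \emph{IEEE Int. Symp. Inform. Theory}, 2018.
\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke. Shattering in pure spherical spin glasses. \emph{Comm. Math. Phys.} 406, 2025.
\bibitem{Fyo} Y.~V. Fyodorov. High-dimensional random fields and random matrix theory. \emph{Markov Process. Related Fields} 21, 2015.
\bibitem{Gue} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.
\bibitem{HMP} B.~Huang, A.~Montanari and H.~T. Pham. Sampling from spherical spin glasses in total variation via algorithmic stochastic localization. arXiv:2404.15651.
\bibitem{JLM} A.~Jagannath, P.~Lopatto and L.~Miolane. Statistical thresholds for tensor PCA. \emph{Ann. Appl. Probab.} 30, 2020.
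\bibitem{Joh} K.~Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.
\bibitem{Kim} T.~Kim. Non-shattering at and above the dynamical temperature in the spherical pure $p$-spin model. arXiv:2608.14369.
\bibitem{KPV} J.~Kurchan, G.~Parisi and M.~A. Virasoro. Barriers and metastable states as saddle points in the replica approach. \emph{J. Phys. I France} 3, 1993.
\bibitem{PT} D.~Panchenko and M.~Talagrand. On the overlap in the multiple spherical SK models. \emph{Ann. Probab.} 35, 2007.
\bibitem{Second} E.~Subag. The complexity of spherical $p$-spin models: a second moment approach. \emph{Ann. Probab.} 45, 2017. arXiv:1504.02251.
\bibitem{Geo} E.~Subag. The geometry of the Gibbs measure of pure spherical spin glasses. \emph{Invent. Math.} 210, 2017. arXiv:1604.00679.
\bibitem{TAP} E.~Subag. The free energy of spherical pure $p$-spin models: computation from the TAP approach. \emph{Probab. Theory Related Fields} 186, 2023.
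\bibitem{Survey} E.~Subag. Geometry of spherical spin glasses. arXiv:2601.15966.
\bibitem{SZ} E.~Subag and O.~Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. \emph{Probab. Theory Related Fields} 168, 2017.
\bibitem{Tal} M.~Talagrand. Free energy of the spherical mean field model. \emph{Probab. Theory Related Fields} 134, 2006.
\end{thebibliography}

\end{document}
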